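\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\lb}{[\negthinspace[}
\newcommand{\rb}{]\negthinspace]}
\def\AAA{{\mathbf A}}
\def\FF{{\mathbf F}}
\def\GG{{\mathbf G}}
\def\PP{{\mathbf P}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\ZZ{{\mathbf Z}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\fra{\mathfrak{a}}
\def\frb{\mathfrak{b}}
\def\frm{\mathfrak{m}}
\def\frp{\mathfrak{p}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Der}{Der}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
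\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[ACC for $a$-log canonical thresholds]{The Ascending Chain Condition
for $a$-log canonical thresholds on varieties with bounded singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Fernex and Musta\c{t}\u{a} proved the Ascending Chain Condition for mixed
log canonical thresholds on locally complete intersection varieties of bounded
dimension. We prove it for $a$-log canonical thresholds, for every $a\geq 0$,
and for minimal log discrepancies. The ambient space may also vary in an
arbitrary bounded collection of log canonical singularities, of any dimension.
We deduce this from a uniform bound for the divisors that compute minimal log
discrepancies, conjectured by Musta\c{t}\u{a} and Nakamura for a fixed klt germ.
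\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic zero. A
\emph{pair} $(X,\Delta)$ consists of a normal variety and an effective
$\QQ$-divisor such that $K_X+\Delta$ is $\QQ$-Cartier. An \emph{$\RR$-ideal} is
a formal product $\fra=\prod_j\fra_j^{\lambda_j}$ of nonzero ideals, with
exponents $\lambda_j\geq0$. The log discrepancy of a prime divisor $E$ over $X$
is
$$a_E(X,\Delta,\fra)=a_E(X,\Delta)-\ord_E(\fra),\quad\text{where}\quad
\ord_E(\fra)=\sum_j\lambda_j\ord_E(\fra_j).$$
For a proper closed subset $W\subset X$, the minimal log discrepancy
$\mld_W(X,\Delta,\fra)$ is the infimum of these numbers over the divisors with
center in $W$. We set it equal to $-\infty$ if the infimum is negative. When
$\mld_W(X,\Delta,\fra)\geq a\geq 0$, the \emph{$a$-log canonical threshold} of
an $\RR$-ideal $\frb$ is
$$\lct^a_{W,\fra}(X,\Delta,\frb):=
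\sup\{c\geq 0\mid \mld_W(X,\Delta,\fra\cdot\frb^c)\geq a\}.$$
Taking $a=0$, $\Delta=0$ and $W=V(\frb)$ gives the mixed log canonical threshold
of \cite{dFM}.

The main theorem of \cite{dFM} (see also \cite{dFEM1}) says that mixed log
canonical thresholds on locally complete intersection (l.c.i.) varieties of
bounded dimension satisfy the Ascending Chain Condition (ACC). The case $a=0$
was later treated for varieties with bounded singularities in \cite{dFEM2}, and
in general in \cite{HMX}. For $a>0$ the problem is a form of Shokurov's ACC
Conjecture for minimal log discrepancies, which is motivated by the termination
of flips \cite{Sho}. Here much less is known, even on a fixed variety. For a
\emph{finite} set of exponents, log discrepancies are discrete by \cite{Kaw1}
and \cite{Nak}, but this does not control thresholds. For exponents satisfying
the Descending Chain Condition (DCC), the ACC is known on surfaces, on smooth
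threefolds \cite{Kaw2}, and on fixed or bounded threefolds (see \cite{CL} and
the references there). In higher dimension, \cite{CL} treats the case in which
the boundary is bounded along with the variety.

In this paper we only bound the singularities of the ambient pair. A
\emph{family of pairs} is a pair $(\cX,\cD)$ with a flat morphism to a smooth
variety $S$, such that the fibers are normal and have no component in the
support of $\cD$. A set $\cP$ of pairs has \emph{bounded singularities} if there
are finitely many families such that every member of $\cP$ is \'etale locally
isomorphic to closed fibers of these families. This is modeled on the definition
in \cite{dFEM2}. Any single pair is an example, and so is the set of smooth
varieties of bounded dimension.

\begin{theorem}\label{thm1}
Let $\cP$ be either a set of log canonical pairs with bounded singularities, or
the set of log canonical l.c.i. varieties of dimension $\leq n$. Let
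$I\subset\RR_{\geq 0}$ satisfy DCC. Then the sets
$$\{\lct^a_{W,\fra}(X,\Delta,\frb)\}\quad\text{and}\quad
\{\mld_W(X,\Delta,\fra)\}$$
satisfy the Ascending Chain Condition, where $(X,\Delta)\in\cP$, the subset $W$
is arbitrary, and $a$ and the exponents of $\fra$ and $\frb$ lie in $I$.
\end{theorem}

We obtain this from a statement about individual divisors. Given
$(X,\Delta,\fra)$, we say that a divisor $E'$ is a \emph{substitute} for $E$ if
the two have the same center on $X$, and
$$a_{E'}(X,\Delta,\fra)\leq a_E(X,\Delta,\fra)\quad\text{or}\quad
a_{E'}(X,\Delta,\fra)<0.$$
This relation is reflexive and transitive.

\begin{theorem}\label{thm2}
Let $\cP$ be a set of log canonical pairs with bounded singularities, and let
$I\subset\RR_{\geq0}$ satisfy DCC. There is $\ell$ with the following property.
For every $(X,\Delta)\in\cP$ and every $\RR$-ideal $\fra$ with exponents in $I$,
every prime divisor over $X$ has a substitute $E'$ with
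$a_{E'}(X,\Delta)\leq\ell$.
\end{theorem}

For a fixed klt germ and a finite set $I$, this proves Conjecture~1.1 of
Musta\c{t}\u{a} and Nakamura \cite{MN}. It also gives the $\frm$-adic
semicontinuity of minimal log discrepancies (Corollary~\ref{adic}). We do not
prove the full ACC Conjecture for minimal log discrepancies, in which only the
dimension is bounded.

The idea of the proof is to subtract a fixed divisor from any $E$ with
$a_E(X)\gg0$. The arcs associated to $E$ move very little in some of the
coordinate directions. Once we freeze the other coordinates, only a Taylor
polynomial of bounded degree of $\fra$ matters, so the problem lives in a family
of finite type. On a toroidal model of this family one can split off part of the
contact of an arc with the boundary. This changes the Taylor coefficients, and
we recover the original ones by semicontinuity of fiber dimension, in the spirit
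of \cite{EMY}. When $X$ is singular, the dimension count works only if the part
that was split off can be moved into the smooth locus. We show in
Theorem~\ref{smoothing} that on a klt variety this is always possible after a
ramified reparametrization. Lower semicontinuity of minimal log discrepancies
has recently been announced by Landi \cite{Lan} and by Liu (see \cite{GNS}); we
do not use these results.

\section{Deformations of arcs}

In this section we describe a parameter space in which an arc can break into
several arcs. We denote by $\kappa,\kappa',\ldots$ algebraically closed
extensions of $k$.

An \emph{arc} on an $n$-dimensional variety $X$ is a $k$-morphism
$\gamma\colon\Spec R\to X$, where $R=\kappa\lb t\rb$. Its \emph{center} is the
image of the closed point. It is \emph{fat} if it is dominant. It has \emph{type
$dE$} if it is fat and $\ord_\gamma=d\cdot\ord_E$. For a suitable coefficient
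field and uniformizer of $R$, an arc of type $dE$ is obtained from
$\widehat{\cO}_E\simeq k(E)\lb\pi\rb$ by extending the field and setting
$\pi=t^d$.

A $k$-derivation of $R$ determines a tangent vector along $\gamma$. Hence we can
evaluate a pluricanonical form $\omega$ on $n$ derivations, provided that $X$ is
smooth and $\omega$ is regular at the generic point of the arc. We write $\ord$
for the $t$-adic order.

\begin{lemma}\label{divisor}
Let $X$ be normal, let $\omega$ generate $\cO(rK_X)$, and let
$\fra_1,\ldots,\fra_p$ be nonzero ideals. Let $\gamma$ be a fat arc whose center
is not the generic point, and let $\theta_1,\ldots,\theta_n$ be derivations of
$R$ preserving $tR$. Then there are a divisor $E$ with the same center as
$\gamma$ and an integer $\mu\geq1$ such that
$$\mu\cdot\ord_E(\fra_j)=\ord_\gamma(\fra_j)\ \text{for all}\ j,\qquad
\mu\cdot a_E(X)\leq\tfrac1r\ord\omega(\theta_1,\ldots,\theta_n).$$
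\end{lemma}

\begin{proof}
Take a log resolution $Y$ of the $\fra_j$ and of the ideal of the center, with
boundary $F=\sum F_\alpha$, and put $v_\alpha=\ord_\gamma(F_\alpha)$. The
$\theta_j$ give sections of $T_Y(-\log F)$ along the lifted arc, so
$\ord\omega(\theta_1,\ldots,\theta_n)\geq r\sum v_\alpha a_{F_\alpha}(X)$. Let
$\mu\cdot\ord_E$ be the monomial valuation with weights $v_\alpha$ along the
stratum through the center of the lifted arc.
\end{proof}

The next construction is a version with several points of the one in \cite{Dri}.
Let $X$ be affine, and let $x=(x_1,\ldots,x_n)\colon X\to\AAA^n$ be dominant.
Choose $\xi\in\cO(X)$ with $k(X)=k(x,\xi)$, and let $P_1\in k[x,\Xi]$ be its
irreducible equation. Choose generators $y_a$ of $\cO(X)$, and a nonzero
$c\in k[x]$ that is divisible in $\cO(X)$ by $\partial_\Xi P_1(x,\xi)$ and
satisfies $cy_a\in k[x,\xi]$ for all $a$. Put $P=cP_1$ and $h=\partial_\Xi P$.
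Then
$$\cO(X)[1/h]=k[x,\Xi][1/h]/(P),\qquad hy_a=G_a(x,\xi)$$
for some polynomials $G_a$, and $h$ and $c$ have the same zeros on $X$. In
particular, $h$ vanishes on $X_{\rm sing}$. By enlarging $c$ we can make $h$
divisible by any given nonzero function.

Fix $\nu\geq1$. For a $k$-algebra $A$, let $\cM(A)$ be the set of $(q,\phi)$,
where $q\in A[t]$ is monic of degree $\nu$, and
$$\phi\colon\cO(X)\longrightarrow A[t]^\wedge_q:=\varprojlim A[t]/(q^N)$$
is a $k$-algebra homomorphism such that $\phi(h)$ is $q$ times a unit. A point
of $\cM(\kappa)$ is a \emph{configuration} of arcs
$\Spec\kappa\lb t-t_j\rb\to X$, one for each root $t_j$ of $q$. The \emph{total
order} of a function on a configuration is the sum of its orders along these
arcs. For $N\geq3$, let $\cM_N\subset\cM$ be defined by the condition that the
$\phi(x_i)$ are polynomials of degree $<N\nu$.

\begin{proposition}\label{moduli}
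For every $N\geq 3$, the following hold:
\begin{enumerate}
\item[i)] If $(q,\phi)\in\cM(A)$ and $x'\equiv\phi(x)$ mod $q^N$, then there is
$(q,\phi')\in\cM(A)$ with $\phi'(x)=x'$ and $\phi'\equiv\phi$ mod $q^{N-2}$.
\item[ii)] $\cM_N$ is a scheme of finite type, and
$\cM\simeq\cM_N\times\AAA^\infty$. The projection $\rho_N\colon\cM\to\cM_N$ is
given by {\rm i)}, with $x'$ the remainder of $\phi(x)$ mod $q^N$.
\item[iii)] The map $\cM_N\to\AAA^{nN\nu}$ given by $\phi(x)$ has finite fibers.
\item[iv)] The total order of a function $f$ dividing $h$ is locally constant
on $\cM$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider triples consisting of $q$, of $x\in (A[t]^\wedge_q)^n$, and of
$\overline\xi\in A[t]$ of degree $<2\nu$, such that
$$h(x,\overline\xi)=q\cdot(\text{unit}),\qquad
P(x,\overline\xi)\equiv0\ \text{mod}\ q^3,\qquad
G_a(x,\overline\xi)\equiv 0\ \text{mod}\ q.$$
These conditions are locally closed, and they only involve $x$ mod $q^3$. The
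polynomial $q^{-3}P(x,\overline\xi+q^2\zeta)$ in $\zeta$ is linear mod $q$, with
invertible leading coefficient. By Hensel's Lemma, $P(x,\Xi)$ has a unique root
$\xi\equiv\overline\xi$ mod $q^2$. Since $q$ is a nonzerodivisor, this root
determines $\phi$. Thus the triples correspond bijectively to the points of
$\cM(A)$. A change of $x$ by a multiple of $q^N$ changes $\xi$ by a multiple of
$q^{N-1}$, and each $\phi(y_a)$ by a multiple of $q^{N-2}$. This gives i) and
ii).

For iii), the roots of $q$ are among those of the nonzero polynomial $c(x(t))$,
and at each of them there are finitely many choices for $\xi$. For iv), the
total order of $f$ is $\dim\kappa[t]/(q,\phi(f))$, so it is upper
semicontinuous. The same holds for $h/f$, and the two orders add up to $\nu$.
\end{proof}

A \emph{deformation} of an arc is an extension to $\Spec A\lb t\rb$, where $A$
is a power series ring over $\kappa$. By Weierstrass preparation, deformations
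over $A$ of all the arcs of a configuration $\beta$ give a point of $\cM(A)$.
Its geometric generic point is a configuration that specializes to $\beta$. We
call the arcs of this configuration the \emph{nearby arcs}. Each of them is the
composition of one of the deformations with an injective map
$A\lb t-t_j\rb\to\kappa'\lb t-t'\rb$, centered at a prime of height one. In
particular, the nearby arcs of a fat arc are fat.

\begin{remark}\label{flat}
If an arc is centered at a smooth point, we can deform it by adding independent
parameters to a system of \'etale coordinates. This deformation is a flat
morphism, so it maps primes of height one to points of codimension $\leq1$.
\end{remark}

\begin{lemma}\label{dimension}
Write $x=(x',\eta)$, where $x'=(x_1,\ldots,x_{n'})$. Let $\beta\in\cM_N(\kappa)$
have arcs $\beta_j\colon\Spec R_j\to X$. Suppose that $\beta_j$ is the
composition of a section of a smooth $R_j$-scheme $Y_j$ of relative dimension
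$n'$ with a morphism $Y_j\to X$, and that $\eta$ pulls back to elements of
$R_j$. Suppose also that the relative form $dx_1\wedge\cdots\wedge dx_{n'}$ has
order $o_j\leq N$ along the section. Then the deformations of $\beta$ in $\cM_N$
that come from deformations of these sections form a smooth formal subscheme of
dimension $n'N\nu-\sum_jo_j$, on which $\phi(\eta)$ is constant.
\end{lemma}

\begin{proof}
Let $V\simeq\bigoplus_j(R_j/q^N)^{n'}$ be the space of $n'$-tuples of
polynomials of degree $<N\nu$. Consider the functor of Artin rings that
parametrizes deformations of the sections on which $x'$ is given by a common
element of $V$. It commutes with fiber products. Via $dx'$, the first order
deformations of the $j$th section form a submodule
$\Lambda_j\subseteq R_j^{n'}$ of colength $o_j$, which therefore contains
$q^NR_j^{n'}$. Hence
$V\oplus\bigoplus\Lambda_j\to\bigoplus R_j^{n'}$ is surjective. It follows that
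the functor is unobstructed. Its tangent space is the kernel of this map, which
has the asserted dimension and embeds in $V$. So the functor is pro-represented
by a power series ring, and its map to the completion of $\cM_N\otimes\kappa$ at
$\beta$ is a closed immersion.
\end{proof}

We say that an arc is \emph{smoothable} if it extends to
$\Phi\colon\Spec R\lb s\rb\to X$ in such a way that all points other than the
closed one map to $X_{\rm sm}$. Arcs with smooth center are smoothable. If
$\gamma(t)$ is smoothable, then so is $\gamma(t^d)$. Let $\cM^\circ\subseteq\cM$
be the open set of configurations all of whose centers are smooth points. It is
the inverse image of an open subset of $\cM_3$.

\begin{proposition}\label{closed}
A configuration lies in the closure of $\cM^\circ$ if and only if all its arcs
are smoothable. In particular, a fat arc is smoothable if it has a deformation
whose nearby arcs are smoothable.
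\end{proposition}

\begin{proof}
Smoothings of the arcs give a point of $\cM(\kappa\lb s\rb)$ with generic point
in $\cM^\circ$. Conversely, by curve selection in $\cM_3\otimes\kappa$, a
configuration in the closure is the special point of such a
$\kappa\lb s\rb$-point. This gives a deformation $\Phi$ of each of its arcs. A
nonclosed point of $\Phi^{-1}(X_{\rm sing})$ would lie in $V(q)$, and so would
give a nearby arc with singular center.
\end{proof}

It follows that smoothability of a fat arc is unaffected by extending $\kappa$.
Thus if one arc of type $dE$ is smoothable, then all of them are.

\begin{corollary}\label{push}
Let $f\colon Z\to X$ be a dominant morphism of varieties. Suppose that
$f\circ\delta$ is smoothable for every fat arc $\delta$ on $Z$ whose center has
codimension one. Then $f\circ\delta$ is smoothable for every smoothable fat arc
$\delta$ on $Z$.
\end{corollary}

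\begin{proof}
If the center of $\delta$ is smooth, apply Proposition~\ref{closed} to the image
of the deformation in Remark~\ref{flat}. In general, apply it to the image of a
smoothing of $\delta$, and use the previous case.
\end{proof}

\begin{lemma}\label{jacobian}
Let $X$ be normal, let $\omega$ generate $\cO(K_X)$, and let $\gamma$ be a
smoothable arc. For any $k$-derivations $\theta_1,\ldots,\theta_n$ of $R$ we
have $\ord\omega(\theta_1,\ldots,\theta_n)\geq0$. The inequality is strict if
the center of $\gamma$ is singular.
\end{lemma}

\begin{proof}
Let $\Phi$ be a smoothing, and extend the $\theta_j$ to $R\lb s\rb$
coefficientwise. The function $\omega(\theta_1,\ldots,\theta_n)$ is regular on
the punctured spectrum, hence lies in $R\lb s\rb$. This gives the inequality.
Suppose that it is a unit. Then the $\theta_j$ give a basis of $\Phi^*T_X$ on
the punctured spectrum. Hence there are $f_j\in R\lb s\rb$ such that
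$\theta=\partial_s-\sum f_j\theta_j$ kills all functions coming from $X$. So
$\theta$ preserves the pull-back of the ideal of $X_{\rm sing}$. This ideal
contains a power of $s$, and $\theta(s)=1$, so it is the unit ideal.
\end{proof}

\section{Smoothing arcs on klt varieties}

The goal of this section is the following result.

\begin{theorem}\label{smoothing}
If $X$ is klt, then there is $d\geq1$ such that $\gamma(t^d)$ is smoothable for
every fat arc $\gamma$ on $X$. In particular, arcs of type $dE$ are smoothable
for every divisor $E$ over $X$.
\end{theorem}

We argue by induction on dimension, for all ground fields at once. There is
nothing to prove in dimension $\leq1$. The main step produces rational curves in
the smooth locus of a klt cone. For log del Pezzo surfaces, the existence of
rational curves in the smooth locus is a theorem of Keel and McKernan
\cite{KeM}. We use bend and break with many fixed points, as in \cite{MM},
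together with a rescaling in the style of \cite{Bro}.

Let $C=\Spec B$, with $B=\bigoplus_mB_m$ a graded ring. For a line bundle $L$ on
a curve $\Gamma$, put $C^L=\Spec_\Gamma\bigoplus B_m\otimes L^{-m}$. Sections of
$C^L$ are graded homomorphisms $B\to\bigoplus H^0(\Gamma,L^m)$.

\begin{proposition}\label{cone}
Let $n\geq2$, and assume Theorem~\ref{smoothing} in dimension $n-1$. Let
$C=\Spec\bigoplus_{m\geq0}B_m$ be klt of dimension $n$, with $B_0=k$ and
$K_C\sim0$. Then for some $\kappa$ and some $e\geq1$ there is a section $\psi$
of $C^{\cO(e)}$ over $\PP^1_\kappa$ such that:
\begin{enumerate}
\item[i)] $\psi$ takes values in $C_{\rm sm}$, and $\psi(\infty)$ lies over the
generic point of $C$;
\item[ii)] the pull-back $\cT$ by $\psi$ of the relative tangent bundle is a sum
of line bundles of nonnegative degree.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\omega$ be a homogeneous generator of $\cO(K_C)$. Its weight $w$ is the log
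discrepancy of the valuation given by the grading, so $w\geq1$. Let $y_a$ be
homogeneous generators of $B$, of degrees $m_a>0$. Let $x_1,\ldots,x_n$ be a
homogeneous system of parameters, of degrees $d_i$. Write
$dx_1\wedge\cdots\wedge dx_n=J\omega$, so that $\deg J=\sum d_i-w$. We use the
spaces $\cM$ attached to $x$, with $h$ nonconstant and divisible by $J$.

\smallskip
\noindent\emph{Step 1. There is a nonconstant map
$\psi\colon\AAA^1_\kappa\to C$ such that $\psi(0)$ is the generic point and the
arcs of $\psi$ at all points are smoothable.}

Put $D=2n\sum m_a$. The nonconstant maps $\psi$ with $\deg y_a(\psi)\leq D$ for
all $a$ and $h(\psi(0))\neq0$ form a scheme of finite type. Let $\Sigma$ be the
subset where all arcs are smoothable. On the stratum where $h(\psi)$ has degree
$\nu\geq1$, the set $\Sigma$ is the inverse image of the closure of $\cM^\circ$,
by Proposition~\ref{closed}. It contains the whole stratum $\nu=0$. Thus
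$\Sigma$ is constructible.

If the assertion fails, then some nonzero $f\in B$ vanishes at $\psi(0)$ for all
$\psi\in\Sigma$. Spread out all the data over a finitely generated subring of
$k$. The construction of $\cM_3$ makes sense over this ring, and in every fiber
the smoothable configurations lie in the closure of $\cM^\circ$. By Chevalley's
theorem, after localizing the ring, $f(\psi(0))=0$ for every $\psi$ as above
with smoothable arcs, in every geometric fiber. We will contradict this in
positive characteristic.

A general complete intersection curve in $\Proj B$ avoids the image of
$C_{\rm sing}$, and $fh$ is not identically zero on the cone over it. On a
suitable smooth finite cover $\Gamma$ of this curve we get a line bundle $L$ of
positive degree and a section of $C^L$ with values in $C_{\rm sm}$. Along this
section the relative tangent bundle has determinant $L^w$. Reduce these data to
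an algebraically closed field $\FF$ of positive characteristic. Pulling back by
Frobenius, we make $\deg L$ as large as we like without changing the genus $g$
of $\Gamma$. Put $b=\lfloor w\deg L/n\rfloor-g$. We may assume that
$\deg L\leq2nb$. Choose distinct points $p_1,\ldots,p_b$, and trivializations of
$L$ near them, such that $fh$ does not vanish at the values of the section at
the $p_j$.

The sections with these values form an affine scheme. Its dimension at our
section is at least $w\deg L+n(1-g-b)>0$, by \cite[II.1.7]{Kol1}. A point at
infinity of a curve through our section gives a section over $\FF(\!(s)\!)$ that
takes values in $C_{\rm sm}$ and has the prescribed values at the $p_j$. Its
coordinates $Q_a\in H^0(\Gamma,L^{m_a})(\!(s)\!)$ are not all regular at $s=0$.
We disregard those that are zero. Let $l_{aj}$ be the order of vanishing at
$p_j$ of the coefficient of the lowest power of $s$ in $Q_a$. Since
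$\sum_jl_{aj}\leq m_a\deg L$, there is $j$ with $\sum_al_{aj}\leq D$.

Expand $Q_a=\sum_lQ_{al}(s)\tau^l$ in a local coordinate $\tau$ at this $p_j$.
We have $Q_{a0}\in\FF$, and $\ord_sQ_{al}$ attains its minimum at $l=l_{aj}$.
Therefore
$$\varrho:=\max_{a,\ l\geq1}\frac{-\ord_sQ_{al}}{l}$$
exists and is positive. After extracting a root of $s$, we may assume that
$\varrho\in\ZZ$. Setting $\tau=s^\varrho t$ gives a homomorphism
$B\to\FF[t]\lb s\rb$. Its reduction mod $s$ is a nonconstant map
$\psi\colon\AAA^1\to C$ with $(fh)(\psi(0))\neq0$. For $l>l_{aj}$ we have
$$\ord_sQ_{al}+\varrho l>\ord_sQ_{al_{aj}}+\varrho l_{aj}\geq0,$$
so $\deg y_a(\psi)\leq D$. Finally, the ideal of $C_{\rm sing}$ generates an
ideal of $\FF[t]\lb s\rb$ that contains a power of $s$ and a power of $h$. As
$h(\psi)\neq0$, all arcs of $\psi$ are smoothable. This is the desired
contradiction.

\smallskip
\noindent\emph{Step 2. There is a section $\psi$ of some $C^{\cO(e)}$, with
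$e\geq1$, such that $\psi(\infty)$ is generic and all arcs of $\psi$ are
smoothable.}

Take $\psi$ as in Step~1. Replacing $t$ by a power preserves its properties,
since $\psi(0)$ is a smooth point. So we may assume that
$e=\max_a\deg y_a(\psi)/m_a$ is an integer. Put $\psi'(t)=t^e\cdot\psi(1/t)$,
using the $\GG_m$-action. This is a section of $C^{\cO(e)}$ that is generic at
$\infty$, and its arcs at all $t\neq0$ are smoothable. Moreover,
$y_a(\psi'(0))\neq0$ for some $a$. The action map
$\GG_m\times\{y_a=1\}\to\{y_a\neq0\}$ is finite \'etale. Hence the components of
$\{y_a=1\}$ are klt of dimension $n-1$, and the arc of $\psi'$ at $0$ is a unit
times a fat arc on one of them. By induction, it becomes smoothable after
replacing $t$ by a further power. We rename $\psi'$ as $\psi$.

\smallskip
\noindent\emph{Step 3. A deformation of $\psi$ lies in the smooth locus.}

The arcs of $\psi$ at the roots of $h(\psi)$ give a point $\beta\in\cM_N$, where
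$\nu=e\deg h$ and $N\gg0$. By Proposition~\ref{closed}, it lies on an
irreducible component $H$ of the closure of $\cM^\circ\cap\cM_N$. Apply
Lemma~\ref{dimension} at a general point of $H$, with $n'=n$ and
$Y_j=C_{\rm sm}\times\Spec R_j$. Using Proposition~\ref{moduli}~iv), we get
$\dim H\geq nN\nu-e\deg J$. Now impose the linear conditions
$\deg\phi(x_i)\leq ed_i$ on $H$, and let $Z$ be an irreducible component through
$\beta$ of the resulting set. Then
\begin{equation}\label{lower}
\dim Z\geq\sum_i(ed_i+1)-e\deg J=ew+n.
\end{equation}

We claim that on $Z$ each $\phi(y_a)$ is a polynomial of degree $\leq em_a$. It
is enough to check this over the Artin quotients $A$ of $\cO_{Z,\beta}$. The map
$x\colon C^{\cO(e)}\to\bigoplus\cO(ed_i)$ is \'etale along $\psi$ away from the
roots of $q$, including at $\infty$. Hence over $\PP^1_A\smallsetminus V(q)$ the
section $\phi(x)$ lifts uniquely to a deformation of $\psi$. By uniqueness, this
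lift agrees with $\phi$ over $A[t]^\wedge_q[1/q]$. So it has no poles along
$V(q)$, and the claim follows.

Let now $\kappa$ be the algebraic closure of $k(Z)$, and replace $\psi$ by the
section given by the generic point of $Z$. It is still generic at $\infty$, so
$h(\psi)$ is a constant multiple of $q$. All its arcs are smoothable, by
Proposition~\ref{closed}. Let $\Der_k(\kappa)$ act on the coefficients of
polynomials in $t$. By Proposition~\ref{moduli}~iii), the map
$$\Der_k(\kappa)\longrightarrow H^0\big(\PP^1_\kappa,
\textstyle\bigoplus\cO(ed_i)\big),\qquad\theta\mapsto\theta(x(\psi)),$$
is injective. Let $\cE$ be the subsheaf generated by its image. The leading
coefficients of the $x_i(\psi)$ are algebraically independent, so $\cE$ is the
whole bundle at $\infty$. At $p\in\AAA^1$ its colength is
$\ord_pJ(\psi)+\epsilon_p$, where $\epsilon_p$ is the least order at $p$ of the
functions $\omega(\theta_1,\ldots,\theta_n)$ with $\theta_j\in\Der_k(\kappa)$.
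Since $\cE$ is globally generated,
$$\dim Z\leq h^0(\cE)=\deg\cE+n=ew+n-\sum_p\epsilon_p.$$
Comparing with (\ref{lower}) and using Lemma~\ref{jacobian}, we see that $\psi$
does not meet $C_{\rm sing}$. The sections $\theta(\psi)$ generate $\cT$
generically, which gives ii).
\end{proof}

Recall that a \emph{Koll\'ar component} over a closed point $o$ of a klt variety
$X$ is a prime divisor $E$ on a projective birational model $Y\to X$, which is
an isomorphism away from $o$, such that $E$ is the fiber over $o$, the pair
$(Y,E)$ is plt, and $-E$ is $\QQ$-Cartier and relatively ample.

\begin{corollary}\label{kollar}
Let $n\geq2$, and assume Theorem~\ref{smoothing} in dimension $n-1$. Let $X$ be
affine and klt of dimension $n$, with $K_X\sim0$, and let $E$ be a Koll\'ar
component. Then arcs of type $eE$ are smoothable for some $e\geq1$.
\end{corollary}

\begin{proof}
Let $I_m=\{f\in\cO(X)\mid\ord_E(f)\geq m\}$, and let
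$\cX=\Spec\bigoplus_{m\in\ZZ}I_mu^{-m}$. This is a flat family of finite type
over $\Spec k[u]$, equal to $X\times\GG_m$ where $u\neq0$. Its special fiber
$C=\Spec\bigoplus I_m/I_{m+1}$ is normal and klt; see \cite[\S2.4]{LX}. Since
$C$ is a principal prime divisor we have $K_{\cX}\sim0$, and so $K_C\sim0$.

Take $\psi$ as in Proposition~\ref{cone}. The function $u$ maps $\cX^{\cO(e)}$
to the total space of $\cO(-e)$, and this map is smooth along $\psi$. We view
$\psi$ as a section of it over the zero section. Since $H^1(\PP^1,\cT(ej))=0$
for $j\geq1$, it extends over the formal neighborhood of the zero section. We
obtain
$$\Phi\colon\cO(X)\longrightarrow\prod_{j\geq0}H^0(\PP^1_\kappa,\cO(ej))
\subseteq\kappa\lb s,t\rb,$$
where $s=0$ is the point $\infty$. The initial form of $\Phi(f)$ is
$\psi({\rm in}\,f)$. As $\psi(\infty)$ is generic, the restriction of $\Phi$ to
$s=0$ has type $eE$. The initial forms of the ideal of $X_{\rm sing}$ define a
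subset of $C_{\rm sing}$, because $\cX$ is smooth along $C_{\rm sm}$. Since
$\psi$ avoids $C_{\rm sing}$, the image of this ideal under $\Phi$ generates an
ideal of finite colength. So $\Phi$ is a smoothing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smoothing}]
We may assume that $X$ is affine, and that the theorem holds in smaller
dimension. Let $Y_0\to X$ be a projective log resolution with reduced
exceptional divisor $F_0$. Since $X$ is klt, a $(K_{Y_0}+F_0)$-MMP over $X$ with
scaling terminates and contracts all components of $F_0$
\cite[Theorem~1.8]{Bir}. We show that for each component $E$, arcs on $X$ of
type $eE$ are smoothable for some $e$. We treat the components in the reverse
order of their contraction.

Let $Y\to Z$ be the step that contracts $E$, and let $E+F$ be the transform of
$F_0$ on $Y$. Choose $d$ such that arcs on $X$ of type $dF'$ are smoothable for
all components $F'$ of $F$. The pairs $(Y,E+F)$ and $(Z,F_Z)$ are
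$\QQ$-factorial and dlt. Hence $(Y,E+(1-\frac1d)F)$ is plt and
$(Z,(1-\frac1d)F_Z)$ is klt. Also, $-E$ is ample over $Z$.

Near the generic point of the image of $E$, let $Z'\to Z$ be the index one cover
of $(Z,(1-\frac1d)F_Z)$; see \cite[2.49]{Kol2}. Then $Z'$ is klt, $K_{Z'}\sim0$,
and the ramification index along $F_Z$ is $d$. Let $Y'$ be the normalization of
$Y$ in $k(Z')$, and let $E'$ be the reduced inverse image of $E$. The pair
$(Y',E')$ is plt, so the components of $E'$ are disjoint. The fibers of
$Y'\to Z'$ are connected, so after shrinking $Z'$ we may assume that $E'$ is
prime.

Choose a map from $Z'$ to an affine space that is dominant and generically
finite on the image of $E'$. On the geometric generic fiber of this map, $E'$
gives Koll\'ar components over closed points. Corollary~\ref{kollar} then gives
a smoothable arc on $Z'$ whose type is a multiple of $E'$. A prime divisor on
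$Z'$ either dominates a divisor on $X$, or lies over a component of $F_Z$ with
ramification index $d$. Hence Corollary~\ref{push} applies to $Z'\to X$, and
gives the assertion for $E$.

Finally, choose $d$ that works for all components of $F_0$, and let $\gamma$ be
a fat arc. Near the center of its lift to $Y_0$, extract $d$th roots of the
local equations of the components of $F_0$. The arc $\gamma(t^d)$ lifts to the
resulting smooth variety, and we conclude by Corollary~\ref{push}.
\end{proof}

\section{The Ascending Chain Condition}

We say that a sequence of points is \emph{generic} in a variety if every proper
closed subset contains only finitely many of its terms. By Noetherianity, every
sequence has a subsequence that is generic in some closed subvariety.

We first work in the following setting. Let $S$ be a smooth affine variety, and
let $\cX\subseteq\AAA^M\times S$ be a closed subvariety with canonical
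singularities. Suppose that $\cX$ is flat over $S$, with normal canonical fibers
of dimension $n$, and that $\omega$ generates $\cO(rK_{\cX/S})$. Let $(s_i)_i$
be a generic sequence of closed points of $S$, and let $X_i$ be an affine
variety \'etale over $\cX_{s_i}$.

\begin{proposition}\label{key}
Fix $p\geq0$, and let $\fra_i=\prod_{j=1}^p\fra_{ij}^{\lambda_{ij}}$ be
$\RR$-ideals on $X_i$. Suppose that each sequence $(\lambda_{ij})_i$ is positive
and nondecreasing, with finite limit $\lambda_j$. Let $E_i$ be divisors over
$X_i$ with $m_i:=a_{E_i}(X_i)\to\infty$. Then for some $i$, the divisor $E_i$
has a substitute $E'$ with $a_{E'}(X_i)<m_i$.
\end{proposition}

\begin{proof}
We pass to subsequences freely, and often omit the index $i$.

\smallskip
\noindent\emph{Step 1. Freezing some coordinates.}
Let $\kappa$ be the algebraic closure of $k(E)$, let $R=\kappa\lb t\rb$, and let
$\gamma$ be the arc given by $\widehat\cO_E\simeq k(E)\lb t\rb$. Let $\Theta$ be
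the $R$-module of derivations spanned by $t\partial_t$ and $\Der_k(\kappa)$. It
is the pull-back of the tangent bundle with logarithmic zeros along $E$. Hence
$\omega$ has order $rm$ on a basis of $\Theta$.

Let $z_1,\ldots,z_M$ be the coordinates on $\AAA^M$. We apply Gaussian
elimination, always with a pivot of least order. After reordering the
coordinates, we get a basis $\theta_1,\ldots,\theta_n$ of $\Theta$ and integers
$0\leq e_1\leq\cdots\leq e_n$ such that
$$\theta_jz_a=0\ \text{for}\ a<j,\qquad\ord\theta_jz_j=e_j,\qquad
\ord\theta_jz_a\geq e_j\ \text{for all}\ a.$$
We may assume that the reordering does not depend on $i$, and that each $e_j/m$
has a limit in $[0,\infty]$. The function
$J=(dz_1\wedge\cdots\wedge dz_n)^{r}/\omega$ is regular on $\cX$, so
$\sum e_j\geq m$. Hence there is $l<n$ such that $e_j/m\to0$ exactly for
$j\leq l$. Put
$$\sigma=e_1+\cdots+e_l=o(m),\qquad n'=n-l,\qquad x'=(z_{l+1},\ldots,z_n).$$

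Consider the dominant map $\cX\to S\times\AAA^l$ given by $z_1,\ldots,z_l$, and
the relative form $\omega'=\omega/(dz_1\wedge\cdots\wedge dz_l)^r$. Fix a
resolution $\widehat\cX\to\cX$. There is a nonempty open subset $U=\{g\neq0\}$
of $S\times\AAA^l$ over which $\cX$ is flat with normal fibers, and over which
$\widehat\cX$ is smooth and resolves the fibers. Since $\cX$ is canonical,
$\omega'$ is a regular relative form on $\widehat\cX_U$.

For $a\leq l$, some element of $\Theta$ acts on $k[z_1,\ldots,z_l]$ as
$t^{e_l}\partial/\partial z_a$. So a partial derivative lowers $\ord_\gamma$ by
at most $e_l\leq\sigma$. As $g(s_i,\cdot)$ is a nonzero polynomial of bounded
degree for $i\gg0$, we get
\begin{equation}\label{small}
\ord_\gamma(g)=o(m).
\end{equation}

Let $\delta$ be the arc obtained by composing $\gamma^*$ with the homomorphism
$$\exp\Big(\sum_{j>l}\epsilon_j\theta_j\Big)\colon R\longrightarrow
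R\lb\epsilon\rb\subseteq\kappa'\lb t\rb,$$
where $\kappa'$ is the algebraic closure of the fraction field of
$\kappa\lb\epsilon\rb$. This arc has type $E$, it has the same coordinates
$z_1,\ldots,z_l$ as $\gamma$, and $\delta\equiv\gamma$ mod $t^{e_{l+1}}$.
Setting $\epsilon=0$ shows that along $\delta$ we have
\begin{equation}\label{rel}
\tfrac1r\ord\omega'(\partial_{\epsilon_{l+1}},\ldots,\partial_{\epsilon_n})
\leq m-\sigma.
\end{equation}

\smallskip
\noindent\emph{Step 2. A family of finite type.}
Choose $D\geq1$, independent of $i$, such that $De_{l+1}\lambda_{ij}\geq2m$ for
all $j$ and all $i\gg0$. Let $b$ be the number of monomials of degree $<D$ in
$M$ variables. Let $T_0=\cX\times\AAA^{pb^2}$ parametrize a point $z'\in\cX$
together with $p$ lists, each of $b$ polynomials of degree $<D$ in $z-z'$. On
$\cY_0=\cX\times_{S\times\AAA^l}T_0$, consider the ideal $\frb_0=(z-z')$. For
$1\leq j\leq p$, let $\frb_j$ be generated by $\frb_0^D$ and the $j$th list.

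Modulo the $D$th power of the ideal of the graph of $\gamma$, the ring
$\cO(X_i)\otimes R$ is a quotient of $R[z]/(z-z(\gamma))^D\simeq R^b$. So the
ideal that $\fra_{ij}$ generates in it is spanned over $R$ by $b$ polynomials.
These polynomials and $\gamma$ define an arc $y$ on $T_0$. Arcs on $X_i$ that
are congruent to $\gamma$ mod $t$ are identified with such arcs on $\cX_{s_i}$.
If $\delta'$ is one of them, with the same $z_1,\ldots,z_l$ as $\gamma$, then
\begin{equation}\label{trunc}
\ord_{(\delta',y)}(\frb_j)=
\min\{\ord_{\delta'}(\fra_{ij}),\ D\cdot\ord_{(\delta',y)}(\frb_0)\}.
\end{equation}

We may assume that the generic points of the arcs $\widetilde\delta=(\delta,y)$
form a generic sequence in a subvariety $\cY\subseteq\cY_0$. Let $T$ be the
closure of its image in $T_0$. Then $T$ dominates $S\times\AAA^l$. By
(\ref{rel}), the coordinates $x'(\delta)$ are algebraically independent over
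$R$. Hence $\cY\to T$ has relative dimension $n'$, and $\cY$ is an irreducible
component of $\cX\times_{S\times\AAA^l}T$.

\smallskip
\noindent\emph{Step 3. A toroidal model.}
We blow up the $\frb_j$ and apply weak toroidalization
\cite[Theorem~1.1]{ADK}. This gives proper birational morphisms
$\widetilde Y\to\cY$ and $T'\to T$ from smooth varieties with simple normal
crossing boundaries, and a compatible toroidal morphism $\widetilde Y\to T'$. In
particular, the map on logarithmic tangent bundles is surjective. We may require
that the $\frb_j$ become ideals of divisors supported on the boundary
$\sum F_\alpha$ of $\widetilde Y$. We may also require that the complement of
the boundary be an open subset of $\cY$ that maps to the smooth locus of
$\cX_U\to U$.

As a section of the $r$th power of the relative log canonical bundle, $\omega'$
has a divisor of the form $r\sum c_\alpha F_\alpha$. For a vector $v=(v_\alpha)$
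put
$$c(v)=\sum_\alpha c_\alpha v_\alpha,\qquad
b_j(v)=\sum_\alpha b_{\alpha j}v_\alpha,\quad\text{where}\quad
b_{\alpha j}=\ord_{F_\alpha}(\frb_j).$$
For $i\gg0$ the arc $\widetilde\delta$ lifts to $\widetilde Y$, and from now on
$v$ denotes its vector of contact orders with the $F_\alpha$. The derivations in
(\ref{rel}) give relative logarithmic tangent vectors. Therefore
\begin{equation}\label{contact}
c(v)\leq m-\sigma,\qquad b_j(v)=\ord_{\widetilde\delta}(\frb_j),\qquad
b_0(v)\geq e_{l+1}\to\infty.
\end{equation}

We replace $T'$ by an affine open subset with \'etale coordinates $\eta$ that
contains the images of our arcs, and $\widetilde Y$ by its inverse image. Let
$Y$ be the component of $\cX\times_{S\times\AAA^l}T'$ birational to
$\widetilde Y$. Its open subset $Y_U=\{g\neq0\}$ is flat over $T'$ with normal
fibers. It has canonical singularities, since $\omega'$ is regular on the
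resolution induced by $\widehat\cX$. Let $d$ be the integer given by
Theorem~\ref{smoothing} for $Y_U$.

We may assume that each $v_\alpha/m$ has a limit in $[0,\infty]$, and we call
$\alpha$ \emph{large} if this limit is nonzero. If $\alpha$ is large, then
$\ord_{F_\alpha}(g)=0$ by (\ref{small}). Hence $F_\alpha$ is a divisor over
$Y_U$, and $c_\alpha\geq0$ because $\omega'$ is regular on $\widehat\cX_U$.

\smallskip
\noindent\textbf{Claim.} \emph{Let $v'$ be either $v$, or the vector obtained
from $v$ by subtracting $d$ from one entry $v_\alpha$, with $\alpha$ large. For
$i\gg0$ there are a divisor $E'$ over $X_i$ with the same center as $E$, and an
integer $\mu\geq1$, such that}
$$\mu\cdot a_{E'}(X_i)\leq\sigma+c(v'),\qquad
\mu\cdot\ord_{E'}(\fra_{ij})\geq b_j(v')\quad(1\leq j\leq p).$$

\smallskip
\noindent\emph{Step 4. The Claim implies the proposition.}
Put $a^*=m-\sum_{j\geq1}\lambda_{ij}b_j(v)$. By (\ref{trunc}) and the choice of
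$D$, either $a^*=a_E(X_i,\fra_i)$ or $a^*\leq-m$. Hence the divisor given by the
Claim for $v'=v$ is a substitute for $E$, and we are done if $c(v)<m-\sigma$.
So we may assume that $c(v)=m-\sigma$. Then
\begin{equation}\label{sum}
\sum_{\alpha\ \text{large}}c_\alpha v_\alpha=m-o(m).
\end{equation}
In particular, there is a large $\alpha$ with $c_\alpha>0$. For every such
$\alpha$, the Claim gives $E'$ with $a_{E'}(X_i)<m$ and
$$\mu\cdot a_{E'}(X_i,\fra_i)\leq a^*-d\,\ell_\alpha,\quad\text{where}\quad
\ell_\alpha=c_\alpha-\sum_{j\geq1}\lambda_jb_{\alpha j}.$$
Here we used that $\lambda_{ij}\leq\lambda_j$.

If $a^*$ is not bounded below, then $a_{E'}(X_i,\fra_i)<0$ for some $i$, and we
are done. Otherwise, for $i\gg0$ we have $a^*=a_E(X_i,\fra_i)$ and $b_j(v)=O(m)$
for $j\geq1$. It follows that
$\sum_{\alpha\ \text{large}}\ell_\alpha v_\alpha\geq-o(m)$. Suppose that
$\ell_\alpha<0$ for all large $\alpha$ with $c_\alpha>0$. Then there is
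$\epsilon>0$ with $\ell_\alpha\leq-\epsilon c_\alpha$ for all large $\alpha$,
which contradicts (\ref{sum}). So we can choose $\alpha$ with $c_\alpha>0$ and
$\ell_\alpha\geq0$, and the corresponding $E'$ is a substitute for $E$.

\smallskip
\noindent\emph{Step 5. Proof of the Claim.}
We use the spaces $\cM$ attached to $Y$ and to the functions $(x',\eta)$. Choose
a nonzero $g_1\in k[\eta]$ that is divisible by $g$ on $T'$. Take $h$ divisible
by $J$, by $g_1$, and by a nonzero element of $\frb_0$. We also take it to
vanish wherever the resolutions of $Y$ considered above are not isomorphisms.
Fix $i\gg0$. Then $v'$ has nonnegative entries, $b_0(v')>0$, and
$\widetilde\delta$ is a point of $\cM$ with $q=t^\nu$, for some $\nu\geq1$.

We first find a configuration $\beta$ that specializes to $\widetilde\delta$ and
has the following property:
\begin{itemize}
\item[$(*)$] its arc at $t=0$ has contact vector $v'$ on $\widetilde Y$, and its
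other arcs are centered at points where $Y_U\to T'$ is smooth.
\end{itemize}
If $v'=v$, we take $\beta=\widetilde\delta$. Otherwise, choose \'etale
coordinates $w_j$ on $\widetilde Y$ near the center of $\widetilde\delta$,
adapted to the boundary, with $F_\alpha=\{w_1=0\}$. Deform the arc by
$$w_1(t)\mapsto(1-\tau/t)^d\,w_1(t),\qquad
w_j(t)\mapsto w_j(t)+\tau_jt^K\quad(j>1),$$
where $\tau$ and the $\tau_j$ are parameters, and $K$ exceeds all entries of
$v$. The nearby arc at $t=0$ has contact vector $v'$. At $t=\tau$ we get an arc
of type $dF_\alpha$. All other nearby arcs are centered outside the boundary.
Next we deform the arc of type $dF_\alpha$ by a smoothing in $Y_U$, and then we
deform its nearby arcs as in Remark~\ref{flat}. In both steps we keep the other
arcs fixed. Since $Y_U\to T'$ is smooth in codimension one, the resulting
configuration satisfies $(*)$.

Put $o=c(v')+\frac1r\ord_{\widetilde\delta}(J)$. Choose $N$ such that $N-2$
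exceeds $o$, $\nu$ and all $b_j(v')$, and such that $\rho_N(\beta)$ still
satisfies $(*)$. Let $\cM'\subseteq\cM_N$ be the closed subscheme defined by
$$q(0)=0,\qquad\phi(\frb_j)\equiv0\ \text{mod}\ t^{b_j(v')}\quad(0\leq j\leq p).$$
Consider the map $\pi$ that sends a point of $\cM'$ to the tuple of polynomials
$\phi(\eta)$.

We apply Lemma~\ref{dimension} to $\rho_N(\beta)$. For an arc at $t_j\neq0$,
take for $Y_j$ the pull-back to $R_j$ of the smooth locus of $Y_U\to T'$. Then
$o_j=\frac1r\ord_{t_j}(J)$. For the arc at $t=0$, write each boundary coordinate
on $\widetilde Y$ and on $T'$ as the appropriate power of $t$ times a new
invertible coordinate. This gives two smooth schemes over the ring of the arc,
whose relative tangent bundles are the pull-backs of the logarithmic ones. The
map between them is therefore smooth. Take for $Y_0$ its fiber over the image of
the arc in $T'$. Then $o_0=c(v')+\frac1r\ord_0(J)$, and $\sum o_j=o$ by
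Proposition~\ref{moduli}~iv). The deformations given by the lemma lie in $\cM'$.
So the fiber of $\pi$ has dimension $\geq n'N\nu-o$ at $\rho_N(\beta)$.

By semicontinuity of fiber dimension, the same holds at the specialization
$\rho_N(\widetilde\delta)$. The fiber through this point is a scheme over
$\kappa'$, on which $\phi(\eta)$ is the truncation of $\eta(\widetilde\delta)$
mod $t^{N\nu}$. Let $Z$ be an irreducible component of this fiber through
$\rho_N(\widetilde\delta)$, of dimension $\geq n'N\nu-o$. Consider the
configuration given by the geometric generic point $\Spec\kappa''\to Z$. The
total order of $g_1$ is constant on $Z$, and so is its order at $t=0$. These two
numbers agree at $\rho_N(\widetilde\delta)$. Hence the arcs at $t_j\neq0$ are
centered in $Y_U$.

By Proposition~\ref{moduli}~iii), the vectors $\theta(\phi(x'))$, for
$\theta\in\Der_{\kappa'}(\kappa'')$, form a subspace of codimension $\leq o$ in
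$(\kappa''[t]/q^N)^{n'}$. Let $\Lambda_j$ be the submodule they generate in
$\kappa''\lb t-t_j\rb^{n'}$. Since $o<N$, Nakayama's Lemma shows that the
colengths of the $\Lambda_j$ add up to at most $o$. These derivations kill
$\eta$, so they give tangent vectors relative to $T'$. As $\omega'$ is regular
on $\widehat\cX_U$, the colength of $\Lambda_j$ is at least
$\frac1r\ord_{t_j}(J)$ when $t_j\neq0$. Therefore the colength at $t=0$ is at
most $c(v')+\frac1r\ord_0(J)$. This means that there are
$\theta'_1,\ldots,\theta'_{n'}\in\Der_{\kappa'}(\kappa'')$ such that, along the
arc at $t=0$,
\begin{equation}\label{gain}
\tfrac1r\ord\omega'(\theta'_1,\ldots,\theta'_{n'})\leq c(v').
\end{equation}

We now keep only this arc. By Proposition~\ref{moduli}~i), we can replace its
$\eta$-coordinates by the full series $\eta(\widetilde\delta)$ without changing
$x'$. The arc changes only mod $t^{N-2}$, so (\ref{gain}) and the congruences
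for the $\frb_j$ still hold. Its image in $T'$ has the same center as that of
$\widetilde\delta$, because $Z$ is irreducible and $\eta$ has finite fibers.
Since $\eta$ is \'etale, the two images coincide. Thus we obtain an arc
$(\delta',y)$ on $\cY_0$. As $b_0(v')>0$, we have $\delta'\equiv\gamma$ mod $t$.
So $\delta'$ is an arc on $X_i$ with the same center as $E$, and
$\ord_{\delta'}(\fra_{ij})\geq b_j(v')$ by (\ref{trunc}).

Extend $\theta_1,\ldots,\theta_l$ to derivations of $\kappa''\lb t\rb$ that
preserve the maximal ideal. The $\theta'_j$ kill $z_1,\ldots,z_l$, so
(\ref{gain}) gives
$$\tfrac1r\ord\omega(\theta_1,\ldots,\theta_l,\theta'_1,\ldots,\theta'_{n'})
\leq\sigma+c(v').$$
In particular, $\delta'$ is fat, and the Claim follows from
Lemma~\ref{divisor}.
\end{proof}

We are now ready to prove the theorems stated in the Introduction.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Suppose that for every $i$ there are $(X_i,\Delta_i)$, $\fra_i$ and $E_i$ such
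that all substitutes $E'$ for $E_i$ have $a_{E'}(X_i,\Delta_i)>i$. This property
passes to \'etale neighborhoods of the generic point of the center. So we may
assume that $(X_i,\Delta_i)$ is \'etale over the fiber at $s_i$ of a single
family $(\cX,\cD)\to S$. After passing to a subsequence and restricting to a
smooth locally closed subvariety, we may assume that $(s_i)_i$ is generic in
$S$. We are then free to shrink $S$.

A log resolution shows that, over an open subset of $S$, the non-log canonical
locus of $(\cX,\cD)$ restricts to that of the fibers. We remove this locus. Take
a $\QQ$-factorial dlt model of $(\cX,\cD)$, followed by a $\QQ$-factorial
terminalization of its underlying variety (see \cite{BCHM} and
\cite[\S1.4]{Kol2}). This gives a crepant model $(\cX',\cD')$, with $\cX'$
terminal and $\cD'$ effective and $\QQ$-Cartier. After shrinking $S$, it induces
crepant models $X'_i\to X_i$. Choose $r'$ such that $r'\cD'$ is Cartier. Replace
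$(X_i,\Delta_i,\fra_i)$ by $X'_i$, with no boundary and with the $\RR$-ideal
$\fra_i\cdot\cO(-r'\cD')^{1/r'}$, and add $1/r'$ to $I$. A substitute on $X_i'$
is a substitute on $X_i$, and $a_{E'}(X'_i)\geq a_{E'}(X_i,\Delta_i)$. So our
assumption is preserved. Passing to affine open subsets, we are in the setting
of Proposition~\ref{key}.

Among the divisors with the same center as $E_i$, choose $G_i$ with
$a_{G_i}(X_i)\in\frac1r\ZZ_{>0}$ minimal. By Proposition~\ref{key} with $p=0$,
these numbers are bounded by some $\ell_0$. Discard the factors of $\fra_i$ that
have exponent zero or are trivial at the generic point of the center. For
$i>\ell_0$ the divisor $G_i$ is not a substitute for $E_i$. Hence
$a_{G_i}(X_i,\fra_i)\geq0$, and the exponents of $\fra_i$ add up to at most
$\ell_0$. Since $I$ satisfies DCC, we may assume that the number of factors is
constant, and that each exponent is nondecreasing in $i$.

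Finally, replace $E_i$ by a substitute for which $a_{E_i}(X_i)$ is minimal.
Since $a_{E_i}(X_i)>i$, Proposition~\ref{key} contradicts this minimality.
\end{proof}

The passage from Theorem~\ref{thm2} to its two consequences follows the ideas
of \cite{MN}.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose first that $\cP$ has bounded singularities. The Cartier indices of the
$K_X+\Delta$ are bounded, so for every $\ell$ the numbers
$a_E(X,\Delta)\leq\ell$ form a finite set. The numbers $\ord_E(\fra)$ are finite
sums of elements of $I$, so they satisfy DCC. A finite minimal log discrepancy
is computed by some divisor, and by Theorem~\ref{thm2} we may take this divisor
with $a_E(X,\Delta)\leq\ell$. This gives ACC for minimal log discrepancies.

Suppose that $c_i=\lct^{a_i}_{W_i,\fra_i}(X_i,\Delta_i,\frb_i)$ is strictly
increasing. The exponents of the $\RR$-ideals $\fra_i\cdot\frb_i^{c_{i+1}}$ lie
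in a DCC set. By Theorem~\ref{thm2}, there are divisors $E_i$ with center in
$W_i$ and with $a_{E_i}(X_i,\Delta_i)$ bounded, such that
$a_{E_i}(X_i,\Delta_i,\fra_i\cdot\frb_i^{c_{i+1}})<a_i$. Therefore
$$c_i\leq\frac{a_{E_i}(X_i,\Delta_i)-\ord_{E_i}(\fra_i)-a_i}
{\ord_{E_i}(\frb_i)}<c_{i+1}.$$
The numerators are nonnegative and satisfy ACC, while the denominators are
positive and satisfy DCC. So these fractions cannot be strictly increasing, a
contradiction.

For the l.c.i. case we use the reduction from \cite{dFM}. It is shown there that
a log canonical l.c.i. variety $X$ of dimension $\leq n$ embeds locally in a
smooth variety $A$ of dimension $\leq2n$. Let $\frp$ be its ideal and $e$ its
codimension. By Inversion of Adjunction \cite[Corollary~3.2]{EM}, we have
$$\mld_W(X,\fra\vert_X)=\mld_W(A,\fra\cdot\frp^e)$$
for every proper closed $W\subset X$ and every $\RR$-ideal $\fra$ on $A$ whose
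factors do not vanish identically on $X$. Both invariants in the theorem are
minima over a finite open cover. Hence they occur on smooth varieties of
dimension $\leq2n$, with exponents in $I\cup\ZZ_{\geq0}$, and the first case
applies.
\end{proof}

\begin{corollary}\label{adic}
With $\cP$ and $I$ as in Theorem~\ref{thm2}, there is $N$ with the following
property. Let $(X,\Delta)\in\cP$, let $x\in X$ be a closed point, and let
$\fra=\prod\fra_j^{\lambda_j}$ and $\frb=\prod\frb_j^{\lambda_j}$ have exponents
in $I$. If $\fra_j+\frm_x^N=\frb_j+\frm_x^N$ for all $j$, then
$\mld_x(X,\Delta,\fra)=\mld_x(X,\Delta,\frb)$.
\end{corollary}

\begin{proof}
Take $N$ with $N\lambda>\ell$ for all nonzero $\lambda\in I$. Let $E$ have
center $x$ and $a_E(X,\Delta)\leq\ell$. For each $j$, the orders of $\fra_j$ and
$\frb_j$ along $E$ are either equal or both $\geq N$. Hence
$a_E(X,\Delta,\fra)$ and $a_E(X,\Delta,\frb)$ are either equal or both negative.
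By Theorem~\ref{thm2}, such divisors determine both minimal log discrepancies.
\end{proof}

\end{document}
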